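\documentclass{article}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\F{\mathcal F}
\def\la{\langle}
\def\ra{\rangle}
\def\d{\mathrm d}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\adj{\operatorname{adj}}

\title{Area measures of the initial singularity and Mess' theorem\\ in dimensions $3+1$ and $4+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mess classified the flat $(2+1)$-spacetimes over a closed hyperbolic surface by measured geodesic laminations. In higher dimension a flat spacetime still cuts the hyperbolic space into ideal convex strata, but it was not known whether these strata carry a transverse measure.

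We prove that, in any dimension $d+1$, the Lorentzian area measures of orders $d-1$, $d-2$ and $d-3$ of the initial singularity are given by the same formula as for a polyhedron. This fails without the cocompact group action. It follows that for $d=3$ and $d=4$ the flat spacetimes over a closed hyperbolic $d$-manifold are classified by measured laminations whose leaves are ideal convex sets of codimension one. These laminations are the cycles of least mass in their classes. For $d=3$ the three-dimensional strata have full measure, and the first area measure determines the spacetime.

The same result shows that the boundary of the convex core of a convex cocompact hyperbolic $4$-manifold is, up to a set of measure zero, a union of totally geodesic three-dimensional faces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Area measures of polyhedra and of flat spacetimes}

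Let $P$ be a convex polytope of $\R^{d+1}$. Its area measure of order $k$ sits on the normal cones of the $k$-faces, and there it is the volume of the cone weighted by the volume of the face \cite{Sch14}. Fillastre and Veronelli \cite{FV16} defined area measures $S_0,\ldots,S_d$ for the convex sets of Minkowski space whose Gauss map is onto $\H^d$. For a polyhedron they obtained the same expression:
\begin{equation}\label{eq:pol}\tag{I}
\binom{d}{m}S_{d-m}(P,\omega)=\sum_{e}\vol_{d-m}(e)\,\vol_m(F(e)\cap\omega).
\end{equation}
The sum is over the faces $e$ of dimension $d-m$, and $F(e)\subset\H^d$ is the set of unit normals along $e$. For a general convex set nothing of this kind holds.

Let $M=\H^d/\Gamma$ be a closed hyperbolic manifold. A cocycle $\tau\in Z^1(\Gamma,\R^{d+1})$ defines a group $\Gamma_\tau$ of isometries of Minkowski space and a maximal invariant future convex domain $\Omega_\tau$. The quotients $\Omega_\tau/\Gamma_\tau$ are the future complete, maximal, globally hyperbolic, spatially compact flat spacetimes with linear holonomy $\Gamma$. They are parametrized by $H^1(\Gamma,\R^{d+1})$ \cite{Mes07,Bon05,Bar05}. The \emph{initial singularity} $\Sigma$ is the set of points of $\partial\Omega_\tau$ which lie in a space-like support plane. The unit normals of the support planes at $p\in\Sigma$ form a \emph{stratum} $F(p)\subset\H^d$, which is the convex hull of its points at infinity.

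For $d=2$ the picture is complete. By a theorem of Mess \cite{Mes07}, see also \cite{BB09}, the one-dimensional strata carry a transverse measure, and this gives a bijection between $H^1(\Gamma,\R^3)$ and the measured geodesic laminations of $M$. The lamination has zero area \cite{Thu79,BS85}, and the first area measure of $\Omega_\tau$ is, up to a constant, the product of the transverse measure with the length. Hence \eqref{eq:pol} holds, with an integral in place of the sum.

For $d\geq3$, Bonsante \cite{Bon05} built regular domains from measured geodesic stratifications, and obtained a converse for the domains whose singularity is simplicial. The converse in general was left open. The question is recalled in \cite{FV16}, where the transverse measure of the simplicial case is identified with the first area measure. The difficulty is that strata of codimension at least two could fill open sets and carry this measure themselves (Example~\ref{ex:chords}). Later work on these convex sets concerns the Minkowski problem and its variants \cite{BF17,Abl26,CT26} and the total first area measure \cite{BF20}. We do not know of an earlier result on this question for an arbitrary cocycle.

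\subsection{Content of the paper}

Let $\Sigma_m$ be the set of $p\in\Sigma$ with $\dim F(p)=m$.

\begin{theorem}\label{thm:main}
Let $M=\H^d/\Gamma$ be a closed hyperbolic manifold of any dimension and let $\tau$ be a cocycle. For $m\in\{1,2,3\}$, $m\leq d$, there is a $\Gamma_\tau$-invariant measure $w_m$ on $\Sigma_m$ such that, for any Borel set $\omega\subset\H^d$,
\begin{equation}\label{eq:main}\tag{II}
\binom{d}{m}S_{d-m}(\overline{\Omega_\tau},\omega)=\int_{\Sigma_m}\vol_m(F(p)\cap\omega)\,\d w_m(p).
\end{equation}
\end{theorem}

Section~\ref{sec:back} contains background. In Section~\ref{sec:poly} we show that the Lebesgue measure has \emph{polynomial} conditional densities along the faces of any convex function. Absolute continuity of these conditional measures is a theorem of Caravenna and Daneri \cite{CD10}. The area measures are then given by the homogeneous parts of the polynomials, and \eqref{eq:main} says that the parts of positive degree do not contribute.

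The group enters in Section~\ref{sec:inv}. On a two-dimensional stratum, a linear density gives infinite mass to a spike. On a geodesic stratum, the only densities compatible with a finite mass are constant, and they give invariant measures for the geodesic flow. We show that these measures have dimension zero transversally to the flow, which is too small for an area measure of order at most $d-2$. The reason is that the flow does not expand the distance between two points of $\Sigma$. This argument is in the spirit of Ledrappier's invariance principle \cite{Led86} and of Buzzi's theorem on piecewise isometries \cite{Buz01}. The use of the dynamics of the geodesic flow to exclude geodesic foliations goes back to Zeghib \cite{Zeg93}.

The consequences described below are proved in Sections~\ref{sec:mess} and~\ref{sec:core}.

\subsection{Flat spacetimes}

A \emph{wall} is a closed convex subset of $\H^d$ of dimension $d-1$. A $\Gamma$-invariant measure on the set of walls defines a class in $H^1(\Gamma,\R^{d+1})$ as soon as it satisfies a balancing condition. This extends the polyhedral solution of the Christoffel problem in \cite{FV16}; compare the bending, stamping and branched bending of \cite{JM87,Apa90,Mon26}. We call such a measure a \emph{measured lamination} if the walls are ideal and do not cross. The precise definitions are in Subsection~\ref{sub:def}. They identify measures that differ, for example, by a subdivision of the walls.

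\begin{theorem}\label{thm:mess}
Let $M=\H^d/\Gamma$ be a closed hyperbolic manifold with $2\leq d\leq4$.
\begin{enumerate}
\item The map sending a measured lamination to its class is a homeomorphism from the space of measured laminations of $M$ onto $H^1(\Gamma,\R^{d+1})$.
\item The lamination of class $[\tau]$ is carried by the strata of codimension one of $\Omega_\tau$, and its mass measure is $d\,S_1(\overline{\Omega_\tau},\cdot)$.
\item Among the balanced families of walls of class $[\tau]$, it is the only one of least mass.
\end{enumerate}
\end{theorem}

The case $d=2$ is Mess' theorem. The second point solves the Christoffel problem for initial singularities: the measures that occur are exactly the mass measures of the measured laminations. For $d=3$, Theorem~\ref{thm:main} describes all the area measures, and more can be said.

\begin{theorem}\label{thm:three}
Let $d=3$.
\begin{enumerate}
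\item The three-dimensional strata of $\Omega_\tau$ are countable and cover almost all of $\H^3$.
\item At almost every point of the level set $\{T=t\}$ of the cosmological time, each principal curvature is $0$ or $1/t$.
\item If $\Omega_\tau$ and $\Omega_{\tau'}$ have the same first area measure, then they differ by a translation.
\end{enumerate}
\end{theorem}

\subsection{Convex cores}

The boundary of the convex core of a convex cocompact hyperbolic $3$-manifold is totally geodesic outside of a set of zero area \cite{Thu79}. The cone polar to a convex hull is a regular domain, so our results apply to convex cores and give the statement one dimension higher.

\begin{theorem}\label{thm:core}
Let $\Gamma$ be a torsion-free convex cocompact group of isometries of $\H^4$. Suppose that the convex hull $\mathcal C$ of its limit set has non-empty interior and non-empty boundary.
\begin{enumerate}
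\item Almost every point of $\partial\mathcal C$ lies in a three-dimensional face.
\item At almost every point of the hypersurface at distance $r>0$ from $\mathcal C$, each principal curvature is $\tanh r$ or $\coth r$.
\end{enumerate}
\end{theorem}

\subsection{What remains open}

We do not prove \eqref{eq:main} for $m\geq4$, see Remark~\ref{rem:four}. Hence Theorem~\ref{thm:mess} remains open for $d\geq5$, and Theorem~\ref{thm:three} for $d\geq4$. Also, our transverse measure is a measure on the set of walls. In \cite{Bon05} a vector-valued measure is assigned to every admissible path, and we do not verify that system of axioms.

\section{Background on regular domains}\label{sec:back}

\subsection{Notations}

The space $V=\R^{d+1}$ carries the form $\la x,y\ra=x_1y_1+\cdots+x_dy_d-x_{d+1}y_{d+1}$. The open cone of future time-like vectors is $\F$, and $\H^d\subset\F$ is the unit hyperboloid, with metric $g$. Points of $\partial\H^d$ are identified with future light-like rays. For $\eta\in\H^d$ we use the Euclidean norm
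$$|v|_\eta^2=\la v,v\ra+2\la v,\eta\ra^2,$$
which satisfies $|\la v,v'\ra|\leq|v|_\eta|v'|_\eta$. A convex subset of $\H^d$ is \emph{ideal} if it is the convex hull of its points at infinity. The measure $\vol_F$ is the volume of a convex set $F$ in its own dimension.

\subsection{Strata and cosmological time}

A \emph{regular domain} $\Omega$ is the interior, assumed non-empty, of the intersection of the futures of a family of light-like hyperplanes, not all parallel. For $p\in\partial\Omega$ let
$$F(p)=\{\eta\in\H^d\mid \la y-p,\eta\ra\leq0\ \ \forall y\in\Omega\},$$
and let $\Sigma$ be the set of $p$ with $F(p)\neq\emptyset$. We write $C(p)$ for the cone $\R_{>0}F(p)$. We use the following facts from \cite[Section~4]{Bon05}.
\begin{itemize}
\item Each $F(p)$, $p\in\Sigma$, is a closed ideal convex set of dimension at least one.
\item $\Omega$ is the disjoint union of the cones $p+C(p)$. So any $y\in\Omega$ is written in a unique way as $y=p(y)+T(y)\eta(y)$, with $T(y)>0$ and $\eta(y)\in F(p(y))$.
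\item The \emph{cosmological time} $T$ is $C^1$, with Lorentzian gradient $-\eta$.
\end{itemize}
The closure $\overline{C(p)}$ is the set of $x\in\overline\F$ with $\la y-p,x\ra\leq0$ on $\Omega$. This condition is closed in $(p,x)$, and it gives
\begin{equation}\label{eq:mono}
\la p-p',x\ra\geq0\geq\la p-p',x'\ra\qquad\text{for }x\in\overline{C(p)},\ x'\in\overline{C(p')}.
\end{equation}

\begin{lemma}\label{lem:f}
The function $f(y)=\frac12\la y,y\ra+\frac12T(y)^2$ is convex on $\Omega$. Its Lorentzian gradient is the map $p$, which is locally Lipschitz.
\end{lemma}
\begin{proof}
The gradient is $y-T\eta=p$. Let $y=p+x$, $y'=p'+x'$ and $v=p-p'$. By \eqref{eq:mono}, $\la v,y-y'\ra\geq\la v,v\ra$, and $v$ is orthogonal to a point of the segment $[\eta(y),\eta(y')]$. Hence $\la v,v\ra\geq c|v|^2$, where $c>0$ is uniform for $y,y'$ in a compact set. Both statements follow.
\end{proof}

\subsection{Area measures}

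The level set $N=\{T=1\}$ is the set of sums $p+\eta$ with $\eta\in F(p)$. It is a $C^{1,1}$ space-like hypersurface, with volume form $\d y$. At almost every point of $N$, the differential $A$ of $\eta$ is a symmetric endomorphism of $T_yN=\eta^\perp$, and the differential of $p$ is $I-A$. By \eqref{eq:mono}, $A(I-A)\geq0$, so $0\leq A\leq I$. As $p$ is constant on $p+F(p)\subset N$,
\begin{equation}\label{eq:ker}
T_\eta F(p)\subset\ker(I-A)\quad\text{if $\eta$ is in the relative interior of $F(p)$.}
\end{equation}
We define positive measures $\Theta_0,\ldots,\Theta_d$ on $N$, with bounded densities, by
$$\det(I-A+tA)\,\d y=\sum_{m=0}^dt^m\,\d\Theta_m .$$
The determinant is the Jacobian of $(y,t)\mapsto p+t\eta$. Hence, for Borel sets $G\subset N$ and $J\subset\R_{>0}$,
\begin{equation}\label{eq:steiner}
\vol\{p+t\eta\mid p+\eta\in G,\ t\in J\}=\sum_m\Theta_m(G)\int_Jt^m\,\d t .
\end{equation}
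When the Gauss map is onto $\H^d$, comparison with the definition of the area measures in \cite{FV16} gives
\begin{equation}\label{eq:push}
\eta_*\Theta_m=\binom dm S_{d-m}(\overline\Omega,\cdot).
\end{equation}

\begin{lemma}\label{lem:frost}
Let $K\subset N$ be bounded, with $p$ and $\eta$ bounded on it. There is a constant $c$ such that, for any ball $\omega\subset\H^d$ of radius $r\leq1$, $\Theta_m(K\cap\eta^{-1}(\omega))\leq c\,r^m$.
\end{lemma}
\begin{proof}
Let $o$ be the center of $\omega$. For $p+\eta\in K\cap\eta^{-1}(\omega)$ and $t\leq1/r$, the point $p+t\eta$ is at bounded distance from $to$. These points fill a volume $O(1/r)$, and we apply \eqref{eq:steiner} with $J=(0,1/r]$.
\end{proof}

We write $N_j=p^{-1}(\Sigma_j)\cap N$, and more generally $N_B=p^{-1}(B)\cap N$ for $B\subset\Sigma$.

\begin{example}[\textbf{A foliation by geodesics}]\label{ex:chords}
On the Klein ball of $\H^3$ consider the function $x_1^2+x_2^2$. It is convex and affine on the vertical chords, so it is the convex envelope of its boundary values. Hence it is the support function of a regular domain, whose strata are the vertical chords. There is no two-dimensional stratum, and $S_1$ has a positive smooth density. So \eqref{eq:main} is false without a group.
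\end{example}

\section{Area measures along the strata}\label{sec:poly}

\subsection{Faces of a convex function}

Let $f$ be a $C^1$ convex function on an open convex subset of $\R^n$. Its \emph{faces} are the convex sets $P_q=\{\d f=q\}$. The faces depend upper semi-continuously on $q$, and the sets considered below are Borel.

\begin{lemma}\label{lem:poly}
On the union of the faces of dimension $j\geq1$, the Lebesgue measure is equal to
$$\int\rho_q\vol_{P_q}\,\d w(q),$$
where $w$ is a $\sigma$-finite measure and $\rho_q$ is a polynomial of degree at most $n-j$ on the affine hull of $P_q$.
\end{lemma}
\begin{proof}
We split the set of these faces into countably many Borel subsets $E$ of the following kind. There are linear coordinates $(z,a)\in\R^j\times\R^{n-j}$ and a $j$-simplex $\Delta\subset\R^j$ such that each $P_q$, $q\in E$, is the graph of an affine map $a_q$ over a convex set $D_q\supset\Delta$. Moreover $E$ is bounded and, for each vertex $z$ of $\Delta$, the points $(z,a_q(z))$ stay in a compact subset of the domain of $f$.

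For $z\in\R^j$ let $E_z=\{q\in E\mid z\in D_q\}$. The faces are disjoint, so $q\mapsto a_q(z)$ is injective on $E_z$. Let $m_z$ be the measure on $E_z$ obtained by pulling back the Lebesgue measure of $\R^{n-j}$.

\emph{Fact: let $z_0,\ldots,z_l\in\R^j$ and let $E'\subset\bigcap_iE_{z_i}$ be a Borel set. Suppose that, for $q\in E'$, $a_q(z_i)$ stays in a compact convex subset $K_i$ of the domain of $f(z_i,\cdot)$. For $t_i\geq0$ with $\sum t_i=1$, $m_{\sum t_iz_i}(E')$ is a polynomial in $t$ of degree at most $n-j$.}

Let $\bar q$ be the restriction of $q$ to $\{0\}\times\R^{n-j}$, and consider the finite convex functions
$$\varphi_i(\bar q)=\max_{a\in K_i}\big(\bar q(a)-f(z_i,a)\big).$$
For $q\in E'$ the maximum is attained at $a_q(z_i)$. If it is attained at $a$, then the tangent plane to the graph of $f$ along $P_q$ touches the graph over $(z_i,a)$. So $(z_i,a)\in P_q$ and $a=a_q(z_i)$. It follows that $q\mapsto\bar q$ is injective on $E'$, and that the subdifferential of $\varphi_i$ at $\bar q$ is the point $a_q(z_i)$. As $a_q$ is affine, the subdifferential of $\sum t_i\varphi_i$ at $\bar q$ is the point $a_q(\sum t_iz_i)$.

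Hence $m_{\sum t_iz_i}(E')$ is the Monge--Amp\`ere measure of $\sum t_i\varphi_i$ evaluated on $\{\bar q\mid q\in E'\}$. The Monge--Amp\`ere measure of a positive combination of convex functions on $\R^{n-j}$ is a homogeneous polynomial of degree $n-j$ in the coefficients \cite{RT77}. The fact is proved.

Apply the fact to the vertices of $\Delta$. For $z\in\Delta$, $m_z$ is a polynomial in $z$ whose coefficients are finite signed measures on $E$. Let $w$ be the sum of their total variations. Then $m_z=\rho_q(z)\,\d w(q)$ for $z\in\Delta$, where $\rho_q$ is a polynomial of degree at most $n-j$.

Now let $z_*$ be any point of $\R^j$, and apply the fact to $z_*$ together with the vertices of $\Delta$. The polynomial in $t$ only depends on $z=\sum t_iz_i$. So $m_z(E')$ is a polynomial in $z$ on the convex hull of $\Delta\cup\{z_*\}$, and it is determined by its values on $\Delta$. Exhausting $E_{z_*}$ by sets $E'$ as in the fact, we get $m_{z_*}=\rho_q(z_*)\,\d w(q)$ on $E_{z_*}$.

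By Fubini's theorem, the Lebesgue measure on $\bigcup_{q\in E}P_q$ is the image of $1_{D_q}(z)\rho_q(z)\,\d z\,\d w(q)$ under $(q,z)\mapsto(z,a_q(z))$. On each face, $\d z$ is a constant multiple of $\vol_{P_q}$.
\end{proof}

\subsection{Polynomial densities}

\begin{proposition}\label{prop:poly}
Let $\Omega$ be a regular domain and $1\leq j\leq d$. If $m<j$, then $\Theta_m(N_j)=0$. If $m\geq j$, then on $N_j$
\begin{equation}\label{eq:dis}
\Theta_m=\int_{\Sigma_j}\rho_p\vol_{F(p)}\,\d w(p).
\end{equation}
Here $F(p)$ is identified with $p+F(p)\subset N$, and $\rho_p$ is a homogeneous polynomial of degree $m-j$ on the linear span of $F(p)$, non-negative on $F(p)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:f}, the faces of $f$ are the cones $p+C(p)$. For $p\in\Sigma_j$ they have dimension $j+1$, and their volume form is proportional to $t^j\,\d t\,\d\vol_{F(p)}$. By Lemma~\ref{lem:poly}, for $G\subset N_j$ the left-hand side of \eqref{eq:steiner} is
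$$\int_{\Sigma_j}\int_{G\cap(p+F(p))}\int_Jt^jR_p(t\eta)\,\d t\,\d\vol_{F(p)}(\eta)\,\d w(p),$$
where $R_p$ is a polynomial of degree at most $d-j$, non-negative on $C(p)$. The coefficients of such a polynomial in $t$ are bounded by a constant times its integral over $[1,2]$. So the homogeneous parts of $R_p$ are integrable over compact subsets of $N$, and we can compare the coefficients of $t^m$ in \eqref{eq:steiner}. The polynomial $\rho_p$ is the part of degree $m-j$ of $R_p$. It is non-negative for almost every $p$ because $\Theta_m\geq0$.
\end{proof}

\section{The invariant case}\label{sec:inv}

\subsection{Main statement}

In this section $\Omega$ is a regular domain, invariant under a group $\Gamma$ of isometries. We suppose that the linear part of the action is faithful, discrete and torsion-free, so that $\Gamma$ acts freely and properly on $\H^d$. We fix an invariant Borel set $B\subset\Sigma$ such that $N_B/\Gamma$ has \emph{finite volume}. Then each $\Theta_m$ has finite mass on $N_B/\Gamma$.

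\begin{theorem}\label{thm:inv}
Under these assumptions,
\begin{enumerate}
\item $\Theta_m(N_B\cap N_1)=0$ for any $m\geq2$,
\item $\Theta_3(N_B\cap N_2)=0$.
\end{enumerate}
\end{theorem}

The conditional measures in \eqref{eq:dis} are unique up to a factor on each stratum. So, after removing an invariant null set, $\Gamma$ permutes the polynomials $\rho_p$ up to positive factors. We discard the strata with $\rho_p=0$.

We will use two elementary remarks. Let $X$ be a space with an action of $\Gamma$, an equivariant map to $\H^d$ and an invariant measure $\mu$, finite on $X/\Gamma$.
\begin{itemize}
\item[(a)] The image of $\mu$ under an equivariant bijection of $X$ has the same mass on $X/\Gamma$ as $\mu$.
\item[(b)] The image of $\mu$ under any equivariant Borel map $c:X\to\H^d$ is locally finite. Indeed the preimage of a small ball injects into $X/\Gamma$.
\end{itemize}

\subsection{One-dimensional strata}

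Fix $m\geq2$. Let $Z$ be the set of triples $z=(p,\eta,u)$ with $p\in B\cap\Sigma_1$, $\eta\in F(p)$, and $u$ a unit vector tangent to the geodesic $F(p)$ at $\eta$. It is a double cover of $N_B\cap N_1$. Let $\mu$ be the lift of $\Theta_m$ to $Z$. It is invariant under the flip $u\mapsto-u$. We suppose that $\mu\neq0$, and normalize it by $\mu(Z/\Gamma)=1$. The geodesic flow $\phi_t$ acts on $Z$ and fixes $p$. The endpoints of $z$ are $\xi^\pm=\eta\pm u$.

\begin{lemma}
The measure $\mu$ is invariant under $\phi_t$.
\end{lemma}
\begin{proof}
Write $\rho(z)=\rho_p(\eta)$. By \eqref{eq:dis} and (a), for any $t$,
$$\int_{Z/\Gamma}\frac{\rho(\phi_tz)}{\rho(z)}\,\d\mu(z)=1 .$$
The function $t\mapsto\rho(\phi_tz)$ is a non-negative polynomial in $e^t$ and $e^{-t}$. By Fatou's lemma, for almost every $z$ it tends to $+\infty$ neither when $t\to+\infty$ nor when $t\to-\infty$. Hence it is constant.
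\end{proof}

For $\xi\in\partial\H^d$, let $a_z^\pm(\xi)=\tan(\theta^\pm/2)$, where $\theta^\pm$ is the angle at $\eta$ between $\pm u$ and the direction of $\xi$. We have
\begin{equation}\label{eq:angle}
a^\pm_{\phi_tz}=e^{\pm t}a_z^\pm .
\end{equation}
The next lemma says that $p-p'$ cannot grow as long as the two geodesics stay close.

\begin{lemma}\label{lem:neutral}
Let $z,z'\in Z$ and $v=p-p'$. Let $v^0$ be the component of $v$ orthogonal to the plane spanned by $F(p)$. If $a^+_z(\xi'^+)\leq1/4$ and $a^-_z(\xi'^-)\leq1/4$, then $|v|_\eta\leq2\la v^0,v^0\ra^{1/2}$.
\end{lemma}
\begin{proof}
Rescale $\xi'^\pm$ so that $\la\xi'^\pm,\eta\ra=-1$. Then $|\xi^\pm-\xi'^\pm|_\eta\leq2a^\pm_z(\xi'^\pm)\leq1/2$. By \eqref{eq:mono},
$$0\leq\la v,\xi^\pm\ra\leq\la v,\xi^\pm-\xi'^\pm\ra\leq\tfrac12|v|_\eta .$$
Hence
$$|v|^2_\eta=\la v^0,v^0\ra+\tfrac12\la v,\xi^+\ra^2+\tfrac12\la v,\xi^-\ra^2\leq\la v^0,v^0\ra+\tfrac14|v|_\eta^2 .\qedhere$$
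\end{proof}

\begin{proof}[Proof of point 1 of Theorem~\ref{thm:inv}]
Choose a Borel set $K\subset Z$ on which $p$ and $\eta$ are bounded, which injects into $Z/\Gamma$, and with $\mu(K)\geq3/4$. Fix a visual metric $\dist$ on $\partial\H^d$. There is $C\geq1$ such that, for $z\in K$,
$$C^{-1}\dist(\xi^\pm,\xi)\leq a^\pm_z(\xi)\leq C\dist(\xi^\pm,\xi)\quad\text{whenever }\dist(\xi^\pm,\xi)\leq1/C .$$
Let $r_k=e^{-k}/(4C)$.

We say that $z\in Z$ is \emph{$\delta$-good} if there is no $p'\in\Sigma$ with $|p-p'|_\eta\leq\delta$ such that $F(p')$ has a point at infinity $\xi'$ with
$$\frac1{4eC^2}\leq a_z^+(\xi')\leq\frac14 .$$
This property is $\Gamma$-invariant. Every $z$ is $\delta$-good for some $\delta>0$: otherwise, passing to the limit, the geodesic $F(p)$ would have a third point at infinity.

Let $0<\epsilon<1/2$. Choose $\delta$ such that the points which are not $\delta$-good have measure at most $\epsilon/8$ in $Z/\Gamma$. We call them \emph{bad}. Split $K$ into finitely many pieces such that, for $z,z'$ in the same piece,
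$$\dist(\xi^\pm,\xi'^\pm)\leq r_0,\qquad|p-p'|_\eta\leq\delta/2 .$$

\emph{Fact: let $z,z'$ be in the same piece and let $k\geq0$ be an integer. If $\phi_kz$ is not bad and $\dist(\xi^+,\xi'^+)\leq r_k$, then $\dist(\xi^+,\xi'^+)\leq r_{k+1}$.}

By \eqref{eq:angle}, $a^\pm_{\phi_kz}(\xi'^\pm)\leq1/4$ for both signs. The component $v^0$ is the same for $z$ and $\phi_kz$, and its norm is at most $|p-p'|_\eta\leq\delta/2$. By Lemma~\ref{lem:neutral}, the norm of $p-p'$ at the base point of $\phi_kz$ is at most $\delta$. As $\phi_kz$ is $\delta$-good, $e^ka_z^+(\xi'^+)<1/(4eC^2)$. The fact is proved.

Let $K_n$ be the set of $z\in K$ such that $\phi_kz$ is bad for at most $\epsilon n$ values of $k\in\{0,\ldots,n-1\}$, and such that the flip of $z$ has the same property. The measure $\mu$ is invariant under the flow and the flip, so Markov's inequality gives
$$\mu(K_n)\geq\tfrac34-\tfrac18-\tfrac18=\tfrac12 .$$

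There is an integer $L=L(d)$ such that any subset of $\partial\H^d$ of diameter at most $r_k$ can be split into $L$ sets of diameter at most $r_{k+1}$. Consider the points of $K_n$ that lie in a given piece and have a given set $J$ of bad times. We divide them, by induction on $k$, into groups on which $\xi^+$ has diameter at most $r_k$. For $k=0$ there is one group. If $k\notin J$, by the fact the groups need no further division. If $k\in J$, each group is divided into $L$ groups. At step $n$ there are at most $L^{\epsilon n}$ groups.

The number of possible sets $J$ is at most $e^{\psi(\epsilon)n}$, with $\psi(\epsilon)=-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)$. The same argument applies to $\xi^-$. So, if $P$ is the number of pieces, $K_n$ is covered by at most
$$P\,\big(L^{\epsilon}e^{\psi(\epsilon)}\big)^{2n}$$
sets on which both endpoints have diameter at most $r_n$.

On such a set, $\eta$ stays within $O(r_n)$ of a geodesic segment of bounded length, hence in the union of $O(1/r_n)$ balls of radius $O(r_n)$. By Lemma~\ref{lem:frost} the set has measure $O(r_n^{m-1})$, which is $O(e^{-n})$ because $m\geq2$. Therefore
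$$\tfrac12\leq\mu(K_n)\leq c\,P\,\big(L^{\epsilon}e^{\psi(\epsilon)}\big)^{2n}e^{-n},$$
where $c$ and $P$ do not depend on $n$. For $\epsilon$ small enough the right-hand side tends to $0$, a contradiction.
\end{proof}

\subsection{Two-dimensional strata}

\begin{proof}[Proof of point 2 of Theorem~\ref{thm:inv}]
Here $\rho_p$ is a non-zero linear form on a three-dimensional space, non-negative on $F(p)$. It vanishes on at most two points at infinity of $F(p)$. Let $\theta_p=\rho_p\vol_{F(p)}$.

\emph{Fact: any ideal triangle contained in $F(p)$ has infinite measure for $\theta_p$.}

The form $\rho_p$ is positive on one of the three vertices. Take the upper half-plane model $\{(x,s)\mid s>0\}$ with this vertex at infinity. For large $s$ we have $\rho_p\geq cs$ on the triangle, and $\int s\,\d x\,\d s/s^2$ diverges on a vertical half-strip. The fact is proved.

Consider first the strata such that $\rho_p$ is positive on all the points at infinity of $F(p)$. Then $\rho_p$ is proper on $F(p)$. It is strictly convex, since $\rho_p''=\rho_p>0$ along geodesics. So it has a unique minimum point $c(p)$. The map $p+\eta\mapsto c(p)$ is equivariant, and by the fact it sends a set of infinite conditional measure to each of its values. By (b), these strata have zero measure.

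Each of the remaining strata has one or two points at infinity $\xi_0$ with $\rho_p(\xi_0)=0$. Let $X$ be the set of the corresponding triples $(p,\eta,\xi_0)$, with the lifted measure. It has finite mass modulo $\Gamma$. Let $X'\subset X$ be the set where the whole geodesic from $\xi_0$ through $\eta$ is contained in $F(p)$.

The unit speed flow away from $\xi_0$ acts on $X'$ by equivariant bijections. At time $t$ it multiplies the area by $e^t$. It also multiplies $\rho_p$ by $e^t$, as $\rho_p(\xi_0)=0$. By (a), $X'$ has zero measure.

For a point of $X\setminus X'$, the geodesic from $\xi_0$ through $\eta$ leaves $F(p)$ through a side of $F(p)$. This side is a complete geodesic, because $F(p)$ is ideal. Together with $\xi_0$ it spans an ideal triangle which contains $\eta$ and is contained in $F(p)$. We send $(p,\eta,\xi_0)$ to the center of this triangle. The map is equivariant. For given $(p,\xi_0)$ it takes countably many values, and each value is the image of the whole interior of a triangle. By the fact and (b), $X\setminus X'$ has zero measure.
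\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m\leq3$. By Proposition~\ref{prop:poly}, $\Theta_m$ vanishes on $N_j$ for $j>m$. By Theorem~\ref{thm:inv}, it vanishes on $N_B\cap N_j$ for $1\leq j<m$. On $N_m$ the polynomials $\rho_p$ have degree zero and can be absorbed in $w$. So, on $N_B$,
\begin{equation}\label{eq:final}
\Theta_m=\int_{B\cap\Sigma_m}\vol_{F(p)}\,\d w_m(p).
\end{equation}
The measure $w_m$ is determined by $\Theta_m$, hence it is invariant.

For $\Omega_\tau$ the map $\eta:N\to\H^d$ is proper \cite{Bon05}, so $N/\Gamma_\tau$ is compact and we can take $B=\Sigma$. Then \eqref{eq:main} follows from \eqref{eq:push} and \eqref{eq:final}. \qed

\begin{remark}[\textbf{The range of $m$}]\label{rem:four}
The divergence on a spike is only logarithmic. On an ideal tetrahedron a linear density has finite mass, and so has a quadratic density that vanishes at the vertices of an ideal triangle. These are the two cases which the argument does not exclude for $m=4$.
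\end{remark}

\section{The Christoffel problem for flat spacetimes}\label{sec:mess}

From now on $M=\H^d/\Gamma$ is closed. A $1$-homogeneous function $H$ on $\F$ is \emph{$\tau$-equivariant} if
$$H(\gamma x)=H(x)+\la\tau_\gamma,\gamma x\ra\qquad\forall\gamma\in\Gamma.$$
Its restriction to $\H^d$ is denoted by $h$. The support function $H_\tau$ of $\Omega_\tau$ is the largest $\tau$-equivariant convex function \cite{Bon05,FV16}. It is equal to $\la p,\cdot\ra$ on $C(p)$.

\subsection{Measured laminations}\label{sub:def}

For a wall $F$, let $\nu_F\in V$ be a unit normal of the hyperplane spanned by $F$. It gives an orientation of $F$. The expressions below do not depend on its sign. The set of walls has the topology of Hausdorff convergence on compact sets.

\begin{definition}
A \emph{family of walls} is a $\Gamma$-invariant Borel measure $\lambda$ on the set of walls whose \emph{mass measure} $\mu_\lambda=\int\vol_F\,\d\lambda(F)$ is a Radon measure. Its \emph{mass} is the total mass of the measure induced on $M$. The family is \emph{balanced} if, for any compactly supported smooth $(d-2)$-form $\alpha$ on $\H^d$,
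\begin{equation}\label{eq:bal}
\int\Big(\int_F\d\alpha\Big)\nu_F\,\d\lambda(F)=0 .
\end{equation}
We identify two families if they have the same tensor-valued measure
$$b_\lambda=\int\nu_F\otimes\nu_F\,\vol_F\,\d\lambda(F),$$
and we use the topology of weak convergence of $b_\lambda$.
\end{definition}

For the facets of a cellulation, \eqref{eq:bal} says that the weighted normals sum to zero around each cell of codimension two. This is the condition of \cite{FV16}.

For $x,y\in\F$, the \emph{intersection} of $\lambda$ with the segment $(x,y)$ is
$$i_\lambda(x,y)=\int|\la\nu_F,y-x\ra|\,\d\lambda(F).$$
The integral is over the walls such that $(x,y)$ meets the relative interior of the cone $\R_{>0}F$ transversally. By Fatou's lemma, $i_\lambda$ is lower semi-continuous.

\begin{definition}
A balanced family $\lambda$ is a \emph{measured lamination} if $\lambda$-almost every wall $F$ is ideal and is not crossed, in the following sense: for $x,y$ in the relative interior of $\R_{>0}F$, $i_\lambda(x',y')\to0$ when $(x',y')\to(x,y)$.
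\end{definition}

\begin{lemma}\label{lem:pot}
Let $\lambda$ be a balanced family.
\begin{enumerate}
\item There are a cocycle $\tau$ and a $\tau$-equivariant convex function $H$ such that $\nabla^2h-hg=b_\lambda$. The function $H$ is unique up to a linear form, so the \emph{class} $[\tau]$ of $\lambda$ is well defined.
\item For any $e\in V$ and almost every $x\in\F\cap(\F-e)$, $i_\lambda(x,x+e)$ is the mass on $(0,1)$ of the second derivative of $s\mapsto H(x+se)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider $b_\lambda$ as a $V$-valued $1$-form on $\H^d$ with measure coefficients. Condition \eqref{eq:bal} says that it is closed. So $b_\lambda=\d X$ for a locally integrable map $X:\H^d\to V$, unique up to a constant. Let $h=\la X,\eta\ra$. As $\nu_F$ is orthogonal to $\eta$ on $F$, $\la\d X,\eta\ra=0$. Hence $X=\nabla h-h\eta$ and $\nabla^2h-hg=b_\lambda$.

The $1$-homogeneous extension $H$ of $h$ then satisfies
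\begin{equation}\label{eq:hess}
\partial_e^2H=\int\la\nu_F,e\ra^2\vol_{\R_{>0}F}\,\d\lambda(F)\geq0,
\end{equation}
so it is convex. By invariance of $b_\lambda$, $X\circ\gamma-\gamma X$ is a constant $\tau_\gamma$. This gives the cocycle and the equivariance.

The projection along $e$ multiplies the volume of $\R_{>0}F$ by $|\la\nu_F,e\ra|$, so the second point follows from \eqref{eq:hess} and Fubini's theorem.
\end{proof}

\subsection{The lamination of a spacetime}

\begin{proposition}\label{prop:lam}
Let $d\leq4$, and let $\lambda_\tau$ be the image of $w_{d-1}$ under $p\mapsto F(p)$. Then $\lambda_\tau$ is a measured lamination, $b_{\lambda_\tau}=\nabla^2h_\tau-h_\tau g$ and $\mu_{\lambda_\tau}=d\,S_1(\overline{\Omega_\tau},\cdot)$.
\end{proposition}
\begin{proof}
The last equality is \eqref{eq:main} for $m=d-1$.

Let $X$ be the gradient of $H_\tau$ on $\H^d$. The map $\eta:N\to\H^d$ is proper and locally Lipschitz, with Jacobian $\det A\geq0$. Almost every point of $\H^d$ has exactly one preimage, and there $p=X$. Let $Y$ be a compactly supported smooth vector field on $\H^d$, and let $\beta$ be its contraction with the volume form. By the area formula and Stokes' theorem,
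$$\int_{\H^d}X\,\d\beta=\int_Np\,\eta^*\d\beta=-\int_N\d p\wedge\eta^*\beta=-\int_N(I-A)\adj(A)\,Y\,\d y,$$
where $\adj(A)$ is the adjugate of $A$. So $\nabla^2h_\tau-h_\tau g=\d X$ is the image under $\eta$ of $(I-A)\adj(A)\,\d y$.

The matrix $(I-A)\adj(A)$ is symmetric and non-negative. Its trace is the coefficient of $t^{d-1}$ in $\det(I-A+tA)$, that is, the density of $\Theta_{d-1}$. By \eqref{eq:final}, $\Theta_{d-1}$-almost everywhere $F(p)$ is a wall and $\eta$ is in its relative interior. By \eqref{eq:ker} the matrix then vanishes on $T_\eta F(p)$. Hence
$$(I-A)\adj(A)\,\d y=\nu_{F(p)}\otimes\nu_{F(p)}\,\d\Theta_{d-1},$$
and $\d X=b_{\lambda_\tau}$. In particular $\lambda_\tau$ is balanced, of class $[\tau]$.

The walls are ideal. Let $x,y$ be in the relative interior of the cone $C(p)$, and let $\kappa>0$ be such that $x+s(y-x)\in C(p)$ for $-\kappa\leq s\leq1+\kappa$. For $(x',y')$ close to $(x,y)$, let $\varphi(s)=H_\tau(x'+s(y'-x'))$ and
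$$D(x',y')=\frac{\varphi(1+\kappa)-\varphi(1)}\kappa-\frac{\varphi(0)-\varphi(-\kappa)}\kappa .$$
By convexity, $D$ is at least the mass of $\varphi''$ on $(0,1)$. By Lemma~\ref{lem:pot}, $i_{\lambda_\tau}\leq D$ on a dense set. As $i_{\lambda_\tau}$ is lower semi-continuous and $D$ is continuous, the inequality holds near $(x,y)$. Finally $D(x,y)=0$, because $H_\tau$ is linear on $C(p)$. So the walls are not crossed.
\end{proof}

\subsection{The spacetime of a lamination}

\begin{proposition}\label{prop:conv}
Let $d$ be arbitrary, let $\lambda$ be a measured lamination, and let $H$ and $\tau$ be given by Lemma~\ref{lem:pot}. Then $H=H_\tau$.
\end{proposition}
\begin{proof}
Let $F$ be an ideal wall that is not crossed, and let $x,y$ be in the relative interior of its cone. By Lemma~\ref{lem:pot} there are translates of $[x,y]$, converging to it, along which the mass of the second derivative of $H$ tends to $0$. So $H$ is affine on $[x,y]$, and hence linear on the cone over $F$.

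The function $U=H_\tau-H$ is non-negative. Its restriction $u$ to $\H^d$ is continuous and $\Gamma$-invariant, so $U(x)\leq c\sqrt{-\la x,x\ra}$. On the cone over $F$, $U$ is subadditive. Any $\eta\in F$ is a finite sum of light-like vectors $\xi_i$ at infinity of $F$. If there are $l$ of them, then for $\epsilon>0$
$$(1+l\epsilon)\,U(\eta)\leq\sum_iU(\xi_i+\epsilon\eta)=O(\sqrt\epsilon).$$
So $u=0$ on $F$. This holds for $\lambda$-almost every wall, hence $u=0$ on the support of $\mu_\lambda$.

Suppose that the maximum of $u$ is positive. Near a maximum point $\Delta h-d\,h=\mu_\lambda=0$, and $\Delta h_\tau-d\,h_\tau\geq0$. So $\Delta u\geq d\,u>0$ in the sense of distributions, which contradicts the maximum principle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mess}}

By Proposition~\ref{prop:lam} every class contains a measured lamination, and this lamination has the properties of point 2. By Proposition~\ref{prop:conv}, any measured lamination of class $[\tau]$ has $b_\lambda=\nabla^2h_\tau-h_\tau g$. So the map of point 1 is a bijection.

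If $b_{\lambda_n}$ converges weakly, then the primitives $X_n$ of Lemma~\ref{lem:pot}, normalized to have zero integral against a fixed positive test function, converge as distributions. Hence the cocycles converge.

Conversely, by maximality, $H_{\tau+\tau'}\geq H_\tau+H_{\tau'}$ and $H_{s\tau}=sH_\tau$ for $s>0$. So, for each $x$, $\tau\mapsto H_\tau(x)$ is a finite concave function on the finite-dimensional space of cocycles, and it is continuous. Pointwise convergence of convex functions is locally uniform, so $\nabla^2h_\tau-h_\tau g$ is weakly continuous in $\tau$. This proves point 1.

Let $\lambda$ be any balanced family of class $[\tau]$, with $\tau$-equivariant potential $h\leq h_\tau$. We have $\mu_\lambda-\mu_{\lambda_\tau}=(\Delta-d)(h-h_\tau)$. Integrating over $M$,
$$\mu_\lambda(M)-\mu_{\lambda_\tau}(M)=d\int_M(h_\tau-h)\geq0,$$
with equality only if $h=h_\tau$. This is point 3. \qed

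\subsection{Proof of Theorem~\ref{thm:three}}

By \eqref{eq:mono}, two strata $F(p)$ and $F(p')$ with $p\neq p'$ are separated by a hyperplane. So the three-dimensional ones have disjoint interiors and are countable. The union of the other strata is $\eta(N\setminus N_3)$. By the area formula, its volume is at most
$$\int_{N\setminus N_3}\det A\,\d y=\Theta_3(N\setminus N_3)=0 .$$
This is point 1.

For $d=3$, on $N_j$ all the measures $\Theta_m$ with $m\neq j$ vanish. So almost everywhere on $N_j$ the polynomial $\det(I-A+tA)$ is a multiple of $t^j$, and the eigenvalues of $A$ are $0$ or $1$. The shape operator of $\{T=t\}$ is $A(I-A+tA)^{-1}$, which gives point 2.

Suppose that the first area measures are equal. Then $v=h_\tau-h_{\tau'}$ satisfies $\Delta v-3v=0$, so it is smooth. By Proposition~\ref{prop:lam}, $\nabla^2v-vg=b_{\lambda_\tau}-b_{\lambda_{\tau'}}$. By point 1 the right-hand side is carried by a set of zero volume. Hence $\nabla^2v-vg=0$, and $H_\tau-H_{\tau'}$ is linear. \qed

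\section{Convex cores}\label{sec:core}

Let $\Gamma$ and $\mathcal C\subset\H^4$ be as in Theorem~\ref{thm:core}, and let $\Lambda$ be the limit set. The interior $\Omega$ of the cone
$$\{y\in V\mid\la y,\xi\ra\leq0\ \ \forall\xi\in\Lambda\}$$
is a regular domain, invariant under the linear action of $\Gamma$. Its strata are $F(0)=\mathcal C$ and the faces $F(p)=\mathcal C\cap p^\perp$, where $p$ is an outward normal of a support plane of $\mathcal C$.

Let $B=\{p\in\Sigma\mid0<\la p,p\ra\leq1\}$. As $\mathcal C/\Gamma$ is compact, $N_B$ is relatively compact in $N$ modulo $\Gamma$. So the results of Section~\ref{sec:inv} apply.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The set $N_B$ is invariant under $p+\eta\mapsto sp+\eta$ for $0<s\leq1$. So $p\in\ker A$ almost everywhere on $N_B$, and $\Theta_4(N_B)=0$. By \eqref{eq:final}, almost everywhere on $N_B\cap N_j$ the polynomial $\det(I-A+tA)$ is a multiple of $t^j$. Hence $A$ is an orthogonal projection of rank $j$. In other terms, the tangent space is the sum of a $j$-dimensional space on which $\d p=0$ and of a space on which $\d\eta=0$.

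This property is preserved by the scaling of $p$. By Fubini's theorem it holds at almost every point of the unit normal bundle
$$U=\{(p,\eta)\mid\la p,p\ra=1,\ \eta\in F(p)\},$$
which is a Lipschitz manifold of dimension three.

The map $\eta:U\to\partial\mathcal C$ is locally Lipschitz and onto. Its Jacobian vanishes almost everywhere on the set where $\dim F(p)<3$. Point 1 follows from the area formula.

The hypersurface at distance $r$ from $\mathcal C$ has the locally bi-Lipschitz parametrization $\cosh r\,\eta+\sinh r\,p$ on $U$, and its unit normal is $\sinh r\,\eta+\cosh r\,p$. The shape operator is $\tanh r$ on the directions with $\d p=0$, and $\coth r$ on the directions with $\d\eta=0$. This is point 2.
\end{proof}

\end{document}
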